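\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\on}{\operatorname}
\newcommand{\UU}{\mathfrak U}
\newcommand{\BB}{\mathfrak B}
\newcommand{\WW}{\mathcal W}
\newcommand{\NN}{\mathcal N}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\gl}{\on{gl}}
\newcommand{\cl}{\on{cl}}
\newcommand{\vir}{\mathrm{vir}}

\title[Virasoro constraints for logarithmic GW theory]{Virasoro constraints for logarithmic Gromov--Witten theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety and $D$ a simple normal crossings divisor. We show that the logarithmic Gromov--Witten potentials of $(X,D)$, in all genera, are obtained from the absolute descendant potential of $X$ by differential operators which are supported on $D$ and determined by $D$. From this we derive Virasoro constraints for $(X,D)$. They hold whenever $X$ satisfies the Virasoro conjecture, and they are equivalent to it when the components of $D$ are nef. In particular, they hold for every simple normal crossings divisor in a toric variety or a rational surface.
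\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
The Virasoro conjecture \cite{EHX,Get} is a system of second order equations for the descendant potential of a smooth projective variety $X$. Its second order terms contract two insertions against the diagonal, as in the loop axiom of a cohomological field theory. For a smooth divisor $D\subset X$, constraints in genus zero were found in \cite{FWY}, but the loop axiom fails in relative Gromov--Witten theory \cite{FWY2}. You \cite{You} measured this failure by invariants of root stacks with mid-ages, and proposed the study of relative Virasoro constraints in higher genus.

For target curves such constraints are due to Okounkov and Pandharipande \cite{OP}. For smooth $D$ in any dimension, Guo, Wu and L.~You \cite{GWY} recently constructed relative Virasoro operators. Each is the absolute operator with $T_X$ replaced by $T_X(-\log D)$, plus a boundary matrix. Assuming the Virasoro conjecture for $D$, they prove that their constraints are equivalent to those for $X$. They use the degeneration formula and invert the cap, as in \cite{MP}.

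Here we treat the logarithmic theory \cite{AC,Chen,GS} of an arbitrary simple normal crossings pair. For singular $D$, the only earlier constraints known to us are in genus zero and concern a different theory, that of infinite root stacks \cite{TY}. The difficulty is that logarithmic maps are glued over blow-ups of products of strata, whose cohomology has no K\"unneth decomposition; see \cite{MR,HHS}. So the degeneration formula does not close up on invariants with ordinary insertions.

We use no degeneration of $X$. The absolute and the logarithmic virtual classes both come from a stack of curves with line bundles and sections. There they depend only on the germ of the curve along the markings and the components mapped to $D$. We prove a splitting formula for every cycle with this property.

\subsection{Set-up}
Let $X$ be a smooth complex projective variety of dimension $n$, and let $D=D_1+\dots+D_m$ be a simple normal crossings divisor. Write $\iota_i:D_i\to X$ for the inclusions. Cohomology has complex coefficients, and odd classes obey the Koszul sign rule. For $u\in\mathbb N^m$ put $D_u=\bigcap_{u_i>0}D_i$, with $D_0=X$. For a list $\nu=(u_1,\dots,u_\ell)$ of such vectors put
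\[
D_\nu=\prod_j D_{u_j},\qquad |\nu|=\sum_j u_j\in \mathbb N^m.
\]
The \emph{degree} of a Novikov monomial $Q^\beta$ is $D\cdot\beta=(D_i\cdot\beta)_i$, and $[F]_d$ is the degree $d$ part of a series $F$.

Let $t(z)=\sum_{a\ge0}t_az^a$ with $t_a\in H^*(X)$, and let $Z_X(t)$ be the total descendant potential of $X$. For a list $\nu$ of nonzero vectors and $\delta\in H^*(D_\nu)$, the logarithmic potential is
\[
Z_{\nu,\delta}=\sum_{g,r}\ \sum_{D\cdot\beta=|\nu|}\frac{\hbar^{g-1}Q^\beta}{r!}
\int_{[\overline M^\bullet_{g,r,\nu,\beta}(X,D)]^{\vir}}\on{ev}^*\delta\,\prod_{c=1}^r \on{ev}_c^*t(\psi_c).
\]
The curves may be disconnected, and $g=1-\chi(\mathcal O_C)$. There are $r$ markings of contact order zero and $\ell$ markings of contact orders $u_j$. Let $\alpha=(\nu,\delta)$ run over all lists and over a homogeneous basis of each $H^*(D_\nu)$, containing $1$ if $D_\nu\ne\emptyset$. Put $|\alpha|=|\nu|$, and let $\mathbf Z=(Z_\alpha)$ be the resulting column vector.

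We recall the Virasoro operators \cite{Get,Giv}. Let $\mu$ act on $H^{p,q}(X)$ by $p-n/2$. For $k\ge-1$, the operator $L_k^X$ is the quantization, in the variables $t(z)-z$, of
\[
\mathfrak l_k^X=z^{-1}\left(z^2\partial_z+z(\mu+\tfrac12)+c_1(T_X)\right)^{k+1},
\]
with the constant $\frac1{48}\int_X((3-n)c_n-2c_1c_{n-1})$ added when $k=0$. The Virasoro conjecture for $X$ says that $L_k^XZ_X=0$ for all $k$. As in \cite{GWY}, we define $\mathfrak l^{\log}_k$ and $L_k^{\log}$ by using $T_X(-\log D)$ in all Chern classes.

By the \emph{boundary data} we mean the scheme $D$, together with the restrictions to $D$ of the line bundles $\mathcal O(D_i)$ and of their sections. Let $v_a$ stand for coordinates on $\bigoplus_iH^*(D_i)$, regarded as functions of $t$ by $v_a=(\iota_i^*t_a)_i$. Fix an ample class, and write $\deg$ for the degree against it. Put
\[
R=\mathbb C[[v,\hbar,q^\gamma]],\qquad q^\gamma=\hbar^{-\deg\gamma}Q^\gamma,
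\]
where $\gamma$ runs over the effective curve classes of $D$. For $\phi\in H^*(D_i)$, let $\partial_{a,\phi}$ be the derivative in $t$ in the direction $\iota_{i*}\phi\,z^a$. Let $\WW$ be the algebra of operators $\sum_{\mathfrak m}\mathfrak mP_{\mathfrak m}$, where $\mathfrak m$ runs over the monomials of $R$ and each $P_{\mathfrak m}$ is a polynomial in the $\partial_{a,\phi}$. These are the differential operators \emph{supported on $D$}.

Finally, let $F_0$ and $F_1$ be the connected potentials of $X$ in class $\beta=0$ and in genus zero and one. Let $F_1^{\log}$ be the logarithmic analogue of $F_1$. We set
\[
\NN=\exp(\hbar^{-1}F_0+F_1^{\log}),\qquad \bar Z_X=Z_X/\NN,\qquad \bar Z_\alpha=Z_\alpha/\NN.
\]

\subsection{Main results}

\begin{theorem}\label{thm-virasoro}
For every $k\ge-1$ there is a matrix $B_k$, determined by the boundary data, with the following properties. Its $(\alpha,\alpha')$ entry lies in $\hbar^{-1}R$ and is homogeneous of degree $|\alpha|-|\alpha'|$.
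\begin{enumerate}
\item If $L_k^XZ_X=0$, then
\begin{equation}\label{eq-constraint}
(L_k^{\log}+B_k)\,\mathbf Z=0.
\end{equation}
\item Conversely, \eqref{eq-constraint} implies $[L_k^XZ_X]_d=0$ for all $d\in\mathbb N^m$. So \eqref{eq-constraint} is equivalent to $L_k^XZ_X=0$ when the $D_i$ are nef.
\end{enumerate}
\end{theorem}

The entries of $B_k$ contain no derivatives. They do not involve insertions which vanish on $D$, or curves which leave $D$.

The Virasoro conjecture holds if the quantum cohomology of $X$ is generically semisimple \cite{Giv,Tel}. This includes smooth projective toric varieties \cite{Iri} and rational surfaces \cite{Bay}.

\begin{cor}
If $X$ has generically semisimple quantum cohomology, then \eqref{eq-constraint} holds for all $k$ and for every simple normal crossings divisor $D\subset X$.
\end{cor}

Proofs of the absolute conjecture have been announced for complete intersections \cite{OAI} and for all $X$ \cite{LW}. We use neither. Granting \cite{LW}, the constraints \eqref{eq-constraint} hold for every projective simple normal crossings pair.

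Theorem \ref{thm-virasoro} is deduced from the following unconditional statement. It says that the logarithmic potentials span the $\WW$-module generated by the homogeneous parts of the absolute potential.

\begin{theorem}\label{thm-local}
The following hold, with $P_\alpha$ and $c_\alpha$ determined by the boundary data.
\begin{enumerate}
\item For every $\alpha$ there is $P_\alpha\in\WW$ such that $\bar Z_\alpha=[P_\alpha\bar Z_X]_{|\alpha|}$.
\item For every $P\in\WW$ and $d\in\mathbb Z^m$ there are $c_\alpha\in R$, homogeneous of degree $d-|\alpha|$, such that $[P\bar Z_X]_d=\sum_\alpha c_\alpha\bar Z_\alpha$.
\end{enumerate}
\end{theorem}

\begin{remark}
The logarithmic invariants are determined by the absolute invariants of the strata. This is due to Maulik and Pandharipande \cite{MP} for smooth $D$, and to Maulik and Ranganathan \cite{MR} in general. Theorem \ref{thm-local} is a local form of the reconstruction, with a different proof. What we need is that it is linear in $Z_X$, and that its coefficients do not see the part of the curve outside $D$. The use of a universal target follows \cite{ACW,AW}. Raising contact orders one at a time is Gathmann's method \cite{Gat}. The idea of transporting Virasoro operators through a comparison of potentials appears in \cite{Giv,CGT,GWY}.
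\end{remark}

\begin{remark}
The matrices $B_k$ come from a recursion which involves choices, and we do not have a closed formula for them. We do not treat negative contact orders. For the commutation relations, see Remark \ref{rem-bracket}.
\end{remark}

\section{Local cycles}\label{sec-local}

We write $H_*$ for the Borel--Moore homology of Artin stacks. It has pushforward along proper representable maps, and pullback along quasi-smooth maps. These are functorial and satisfy base change, and pullback to a vector bundle stack is an isomorphism. Pullback of a fundamental class gives the usual virtual class. We refer to \cite{Kha} for these facts. An identity between locally finite sums is understood on each quasi-compact open substack.

\subsection{Germs}
Let $G=\Gm^m$ and $\widetilde G=(\mathbb G_{\mathrm a}\rtimes\Gm)^m$. In this section $H$ is either group, acting on $\mathbb A^m$ through $G$, and $A=[\mathbb A^m/H]$. The case $H=\widetilde G$ is needed only in Proposition \ref{prop-vir}. A map to $A$ consists of line bundles $L_i$ with sections $s_i$, and, if $H=\widetilde G$, of a torsor under each $L_i$. Put
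\[
\partial A=\{s_1\cdots s_m=0\},\qquad A_u=\{s_i=0\text{ whenever }u_i>0\},\qquad A_\nu=\prod_jA_{u_j}.
\]

Let $\UU=\UU_\ell$ be the stack of maps $f:C\to A$ from prestable curves with markings $x_1,\dots,x_\ell$. The curves may be disconnected or empty. The \emph{boundary curve} is the union of the irreducible components mapped into $\partial A$. The \emph{interior} is the union of the other components, and a \emph{neck} is a node where the two meet. At a neck or a marking on the interior, the vanishing orders of the $s_i$ form the \emph{contact vector}.

Let $Y_\nu^\circ\subset\UU$ be the reduced locally closed substack where the boundary curve is empty and $x_j$ has contact vector $u_j$. We allow $u_j=0$, and we allow further unmarked zeros of the $s_i$. Let $Y_\nu$ be its closure. For $H=G$, the stack $Y_\nu^\circ$ parametrizes pointed curves with effective Cartier divisors
\begin{equation}\label{eq-residual}
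R_i=\on{div}(s_i)-\sum_j u_{ji}x_j
\end{equation}
disjoint from the markings. So it is smooth, and smooth curves are dense in it. For $H=\widetilde G$ it is a vector bundle stack over the previous one.

For $H=G$ let $E_u=B\Gm$. Map it to $A_u$ by sending a line $\mathbb T$ to the lines $\mathbb T^{u_i}$, with section $0$ if $u_i>0$ and $1$ if $u_i=0$. For $H=\widetilde G$ define $E_u$ by base change. Put $E_\nu=\prod_jE_{u_j}$. The tangent lines at the markings factor the evaluation map as
\[
Y_\nu^\circ\longrightarrow E_\nu\longrightarrow A_\nu.
\]
The first map is smooth, because $E_\nu$ is a classifying stack. Writing each $u_j\neq0$ as a multiple of a primitive vector, we see that the second is a composition of gerbes, $\Gm$-torsors and an open immersion.

For any $T\to A_\nu$ locally of finite type, put $T^\natural=T\times_{A_\nu}E_\nu$. For a cycle $V$ on $T^\natural$, let $\cl(V)$ be the closure in $T\times_{A_\nu}Y_\nu$ of the pullback of $V$ to $T\times_{A_\nu}Y^\circ_\nu$.

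A \emph{type} $\tau$ consists of a subset $J$ of the markings, a number $h$ of necks, and a list $\nu$ of contact vectors for the necks and for the markings outside $J$. Let
\[
\BB_\tau\subset\UU_{|J|+h}\times A^{\ell-|J|}
\]
be the reduced closed substack where the whole curve maps into $\partial A$, and where the necks and the factors $A$ together map into $A_\nu$. The markings in $J$ and the factors $A$ give another map $\BB_\tau\to A^\ell$. Gluing at the necks is a finite morphism
\[
\gl:\BB_\tau\times_{A_\nu}Y_\nu\longrightarrow\UU.
\]

The \emph{germ} of a geometric point of $\UU$ is the isomorphism class of the formal completion of $(C,x_j,f)$ along the boundary curve and the markings. A formal disc with a map to $A$ is determined by its contact vector $u$, and its automorphisms surject onto those of the point of $E_u$. So germs with ordered necks are the points of the stacks $\BB_\tau^\natural$.

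We also need parameters. For $T\to BH^\ell$ locally of finite type, put $\UU_T=T\times_{BH^\ell}\UU$. The germ of a point of $\UU_T$ includes the point of $T$ and the identification over $BH^\ell$.

\begin{defn}
For a germ $w$, let $S_w\subset|\UU_T|$ be the set of points with germ $w$, and let $[w]$ be the fundamental cycle of its reduced closure. A \emph{local cycle} is a locally finite $\mathbb Q$-linear combination of the cycles $[w]$.
\end{defn}

Thus a local cycle has components of every genus and degree, with coefficients that do not depend on the interior. Each $[w]$ has pure dimension once the total genus and the total degrees are fixed.

\begin{lemma}\label{lemma-comparison}
Let $K$ be an algebraically closed field, and let $x,x'\in\UU_T(K)$ have the same germ. There are a complete local noetherian $K$-algebra $O$ and maps $p,p':\on{Spec}O\to\UU_T$ through $x$ and $x'$ such that:
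\begin{enumerate}
\item $p$ and $p'$ are flat with geometrically regular fibers;
\item the two families have isomorphic completions, compatibly with $T$, along closed subschemes containing the markings and the boundary curves of all fibers.
\end{enumerate}
\end{lemma}

We call $(p,p')$ a \emph{comparison}. By (2), the points $p(\eta)$ and $p'(\eta)$ have the same germ for every $\eta\in\on{Spec}O$.

\begin{proof}
We first ignore $T$. Let $\Sigma\subset C$ be the union of the boundary curve and the markings, let $\hat x$ be the completion along $\Sigma$, and put $U=C\setminus\Sigma$. We claim that $\on{Def}(x)\to\on{Def}(\hat x)$ is smooth.

Take a deformation of $x$ over an Artin ring, and a lift of its completion to a small extension. The nodal curve $U$ lifts. The obstruction to lifting its map lies in $H^1(U,f^*T_A)$. The complex $f^*T_A$ lies in degrees $-1$ and $0$, and its degree $0$ cohomology has finite support on $U$. So this group vanishes.

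The curve $C$ is glued from $U$ and the completion along finitely many punctured formal discs. The maps from these discs to $U$ lift by smoothness. On each of them $f^*T_A$ is a vector bundle in degree $-1$, so the two lifted maps to $A$ are isomorphic. The lifts therefore glue. Flatness of the result follows from the exact sequence
\[
0\to\mathcal O_C\to\widehat{\mathcal O}_{C,\Sigma}\oplus\mathcal O_U\to\bigoplus K((z))\to0
\]
of sheaves on $C$. This proves the claim.

Hence versal deformations of $x$ and of $x'$ both induce versal deformations of $\hat x\cong\hat x'$. Any versal deformation is the pullback of the minimal one to a power series ring \cite[Formal Deformation Theory]{Sta}. After adding variables, we obtain versal families for $x$ and $x'$ over one ring $O$ which induce the same deformation of $\hat x$. Versality and excellence give (1).

In either family, consider the union of the markings and of $\{s_1\cdots s_m=0\}$. It is proper over $O$, and $\Sigma$ is open and closed in its special fiber. Take the corresponding open and closed part. It contains the boundary curve of every fiber, since boundary components specialize to boundary components. Its infinitesimal neighborhoods are proper over $O$. So Grothendieck's existence theorem algebraizes the formal isomorphism, and this gives (2).

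The two maps $\on{Spec}O\to BH^\ell$ are isomorphic. To include $T$, replace $O$ by a versal ring of $T\times_{BH^\ell}\on{Spec}O$.
\end{proof}

\begin{lemma}\label{lemma-criterion}
A local cycle $\zeta$ satisfies $p^*\zeta=p'^*\zeta$ for every comparison. Conversely, let $\zeta$ be locally of pure dimension. If any two geometric points with the same germ admit a comparison with $p^*\zeta=p'^*\zeta$, then $\zeta$ is local.
\end{lemma}

\begin{proof}
We have $p^{-1}(S_w)=p'^{-1}(S_w)$. Pullback by $p$ or $p'$ commutes with closure and preserves reducedness. This proves the first statement.

For the converse, let $\xi$ be the generic point of a component of $\zeta$ of multiplicity $a$, and let $w$ be its germ. Let $\xi'$ be any generic point of $S_w$, and take a comparison through $\xi$ and $\xi'$. Some component of $p^*\zeta$, with generic point $\eta$, satisfies $p(\eta)=\xi$ and has multiplicity $a$. Then $p'(\eta)$ is the generic point of a component of $\zeta$ of multiplicity $a$. It lies in $S_w$ and specializes to $\xi'$, so it equals $\xi'$. Thus every component of $[w]$ occurs in $\zeta$ with multiplicity $a$. By purity of dimension, $\xi$ is the generic point of one of them.
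\end{proof}

We will use this in the following way. Suppose that a line bundle on the support of $[w]$, and a generically nonzero rational section of it, are constructed from $T$ and from jets at the markings. Their pullbacks under a comparison agree. Therefore the divisor of the section is a local cycle.

\subsection{The splitting formula}
For $T\to A_\nu$ and $b\in H_*(T)$, put
\[
b\star[Y_\nu]=\Delta_{A_\nu}^!(b\times[Y_\nu])\in H_*(T\times_{A_\nu}Y_\nu).
\]
For $T\to A^\ell$, the stack $T\times_{A^\ell}\UU$ is closed in $\UU_T$. We write $T_\tau=T\times_{A^\ell}\BB_\tau$.

\begin{prop}\label{prop-split}
Let $\zeta$ be a local cycle supported on $T\times_{A^\ell}\UU$. There are types $\tau_\kappa$, with contact lists $\nu_\kappa$, and classes $b_\kappa\in H_*(T_{\tau_\kappa})$ such that
\[
\zeta=\sum_\kappa\gl_*\left(b_\kappa\star[Y_{\nu_\kappa}]\right)\in H_*(T\times_{A^\ell}\UU).
\]
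Each $\tau_\kappa$ is the type of a point of $T\times_{A^\ell}\UU$, and the $b_\kappa$ of a given type have locally finite supports. If the boundary curve is nonempty on all components of $\zeta$, then it is nonempty on the supports of all $b_\kappa$.
\end{prop}

The point is that one family of classes $b_\kappa$ works for all interiors at once.

\begin{proof}
A geometric point with $h$ necks has $h!$ preimages in $\coprod_\tau T_\tau\times_{A_\nu}Y^\circ_\nu$, one for each ordering of the necks. Hence
\begin{equation}\label{eq-standard}
[w]=\frac1{h!}\sum_V\gl_*\cl(V),
\end{equation}
where $V$ runs over the closures of the points of $\coprod_\tau T_\tau^\natural$ which represent $w$. So consider a stack $T'\to A_\nu$ and an integral closed substack $V\subset T'^\natural$. We may replace $T'$ by the closure of the image of $V$. Call a local cycle on $T'\times_{A_\nu}Y_\nu$ \emph{deeper} if its support is disjoint from $T'\times_{A_\nu}Y^\circ_\nu$.

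\emph{Step 1.} We claim that
\begin{equation}\label{eq-torsor}
V=W^\natural+\sum_c n_c\on{div}(\varphi_c),
\end{equation}
where $W^\natural$ is the pullback of a cycle $W$ on $T'$, and the $\varphi_c$ are finitely many rational functions on integral closed substacks $V_c\subset T'^\natural$. It suffices to check this for each factor of $E_\nu\to A_\nu$. For a gerbe or an open immersion, every cycle is a pullback.

Consider the $\Gm$-torsor of a line bundle $\Lambda$, and let $S$ be the closure of the image of $V$. If $V$ is not the preimage of $S$, it is finite and flat of some degree $e$ over a dense open part of $S$. There it is cut out by the characteristic polynomial of the fiber coordinate. This polynomial is a rational section of $\Lambda^e$ on the preimage of $S$, where $\Lambda$ is trivial. Its divisor is $V$ plus components which do not dominate $S$, and such components are pullbacks. This proves the claim.

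\emph{Step 2.} Regard $\varphi_c$ as a rational function on $\cl(V_c)$. By Lemma \ref{lemma-criterion} its divisor is local. Over $Y_\nu^\circ$ this divisor agrees with $\cl(\on{div}\varphi_c)$. So \eqref{eq-torsor} shows that $\cl(V)-\cl(W^\natural)$ is homologous to a deeper local cycle.

\emph{Step 3.} We compare $\cl(W^\natural)$ with $[W]\star[Y_\nu]$, for $W$ integral. The latter class is obtained from the local cycle $[W\times_{BH^\ell}Y_\nu]$ by imposing equations, one for each pair $(j,i)$ with $u_{ji}=0$. The equation says that $s_i(x_j)$ equals the corresponding section on $T'$. It is a section of a line bundle pulled back from $T'$.

Impose these equations one at a time. On a cycle $[w]$, such a section either vanishes identically or is nonzero on every component. In the first case we cap with the first Chern class of the line bundle. In the second we take its divisor, which is local. Over $Y^\circ_\nu$ all these intersections are transverse, since $Y_\nu^\circ\to A_\nu$ is smooth, and they give the pullback of $W^\natural$. Together with Step 2 we obtain a finite sum
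\begin{equation}\label{eq-step}
\cl(V)=[W]\star[Y_\nu]+\sum_c\theta_c\cap\zeta_c,
\end{equation}
where the $\theta_c$ are cohomology classes on $T'$ and the $\zeta_c$ are deeper local cycles.

\emph{Step 4.} Apply \eqref{eq-standard} to each $\zeta_c$, with $T'$ as the parameter stack, and repeat. The classes $\theta_c$ are absorbed into the next $b_\kappa$ by the projection formula. Gluing the new boundary curve to the old one is a finite map $(T_\tau)_{\tau'}\to T_{\tau''}$, and pushforward along it commutes with $\star$. So all terms have the required form.

It remains to prove local finiteness. Fix a quasi-compact open substack of $T$. Bound the numbers of components and of nodes of $C$. Bound also the Euler characteristic and the degrees of the $L_i$ on every subcurve. This defines a quasi-compact open substack $\mathfrak V\subset T\times_{A^\ell}\UU$.

The cycles $V$ in the recursion form a forest. Call $V$ visible if the image of $\cl(V)$ meets $\mathfrak V$. Suppose that the support of a term on the right of \eqref{eq-step} meets $\mathfrak V$ at some point. Glue the generic point of $V$ to a smoothing of the interior at that point. The new dual graph is a contraction of the old one, so $V$ is visible. In particular, the parent of a visible cycle is visible.

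There are finitely many visible roots, and each cycle has finitely many visible children. From a parent to a child, either the boundary curve gains a component or a contact order increases. Both quantities are bounded on $\mathfrak V$. So only finitely many cycles are visible, and the sum is finite on $\mathfrak V$. Gluing to one fixed smooth interior gives in the same way the local finiteness on each $T_\tau$.
\end{proof}

\section{Absolute and logarithmic invariants}

From now on $H=G$, and a tilde marks the objects for $H=\widetilde G$. Let $e_1,\dots,e_m$ be the standard basis of $\mathbb N^m$. Let $\nu$ be a list of $\ell$ nonzero vectors. A \emph{boundary sum} on $A_\nu\times_{A^\ell}\UU_\ell$ is a sum as in Proposition \ref{prop-split} in which all boundary curves are nonempty. The vectors in each $\nu_\kappa$ are then nonzero, because the markings and the necks map to $\partial A$.

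\subsection{Two universal formulas}
The stack $\UU_0$ has a virtual class, given by the obstruction theory $\bigoplus_iR\pi_*L_i$ over the smooth stack $\mathfrak P$ of curves with $m$ line bundles.

\begin{prop}\label{prop-vir}
The class $[\UU_0]^{\vir}-[Y_\emptyset]$ is a boundary sum.
\end{prop}

\begin{proof}
Let $\widetilde G$ act on $\mathbb A^m\times\mathbb A^1$ by
\[
(a,\lambda)\cdot(s,y)=((\lambda_is_i+a_iy)_i,\,y).
\]
The quotient is smooth over the $y$-line, with fiber $\widetilde A$ over $0$. Let $\mathfrak D$ be the stack of prestable maps to its fibers. Locally on $\mathfrak P$, represent $\bigoplus_i R\pi_*L_i$ by a map of vector bundles $\varphi:\mathcal E_0\to\mathcal E_1$. Torsors under the $L_i$ form the stack $[\mathcal E_1/\mathcal E_0]$, so
\[
\mathfrak D=\left[\{(s,\eta,y)\in\mathcal E_0\times_{\mathfrak P}\mathcal E_1\times\mathbb A^1:\varphi(s)=y\eta\}/\mathcal E_0\right].
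\]
Its fiber over $0$ is the vector bundle stack $\rho:\widetilde\UU_0\to\UU_0$. Let $\zeta$ be the divisor of $y$ on the closure of $\{y\neq0\}$. This is the graph construction of the normal cone of $\{\varphi(s)=0\}$; see \cite[Remark 5.1.1]{Ful}. Hence $\zeta=\rho^*[\UU_0]^{\vir}$.

The proof of Lemma \ref{lemma-comparison} applies to points of $\mathfrak D$ over $0$. We regard $y$ as part of the deformation of $\hat x$, and the lifting problems are governed by the same complex $f^*T_{\widetilde A}$. We obtain $p,p':\on{Spec}O\to\mathfrak D$ with the same $y\in O$. Under either map, the closure of $\{y\ne0\}$ pulls back to the closure of $\{y\ne0\}$ in $\on{Spec}O$. Restricting to $O/y$ gives a comparison for $\widetilde\UU_0$ with $p^*\zeta=p'^*\zeta$. So $\zeta$ is local.

Where the boundary curve is empty, $\UU_0$ is smooth of the expected dimension. So $\zeta-[\widetilde Y_\emptyset]$ is a local cycle with nonempty boundary curves. Apply Proposition \ref{prop-split} to it. Since $\widetilde\BB_\tau\to\BB_\tau$ is a vector bundle stack, each class $\tilde b_\kappa$ is the pullback of a class $b_\kappa$. By functoriality and base change,
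\[
\gl_*(\tilde b_\kappa\star[\widetilde Y_{\nu_\kappa}])=\rho^*\gl_*(b_\kappa\star[Y_{\nu_\kappa}]).
\]
The result follows because $\rho^*$ is injective.
\end{proof}

Given $\nu$, a marking $j$ and an index $i$, let $\nu^+$ be obtained by adding $e_i$ to $u_j$. On $Y_\nu$, the Taylor coefficient of order $u_{ji}$ of $s_i$ at $x_j$ is a section $\sigma$ of $x_j^*(L_i\otimes\omega_C^{u_{ji}})$. The next result is a form of Gathmann's recursion \cite{Gat}.

\begin{prop}\label{prop-gathmann}
If all vectors in $\nu^+$ are nonzero, then $\on{div}(\sigma)-[Y_{\nu^+}]$ is a boundary sum on $A_{\nu^+}\times_{A^\ell}\UU_\ell$.
\end{prop}

\begin{proof}
The cycle $\on{div}(\sigma)$ is local by Lemma \ref{lemma-criterion}. Where the boundary curve is empty, $Y_\nu$ is the smooth stack of pointed curves with arbitrary effective Cartier divisors \eqref{eq-residual}. There the zero scheme of $\sigma$ is the locus $x_j\in R_i$, which is the analogous smooth stack for $\nu^+$. So the difference is a local cycle with nonempty boundary curves, and Proposition \ref{prop-split} applies.
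\end{proof}

\subsection{Potentials}
Let $M_\ell$ be the stack of possibly disconnected $\ell$-pointed stable maps to $X$ which have no contracted connected component of genus at most one. The forgetful map $\pi:M_{\ell+1}\to M_\ell$ is its universal curve. The divisors $D_i$ define a smooth map $X\to A$, and hence a map $\epsilon:M_\ell\to\UU_\ell$ with obstruction theory $R\pi_*f^*T_X(-\log D)$. By functoriality, $\epsilon^![\UU_0]^{\vir}=[M_0]^{\vir}$. Put
\[
M_\nu=M_\ell\times_{X^\ell}D_\nu,\qquad[\nu]=\epsilon^![Y_\nu]\in H_*(M_\nu).
\]
For $\xi\in H_*(M_\nu)$ and $\delta\in H^*(D_\nu)[\psi_1,\dots,\psi_\ell]$, define
\[
\langle\xi\,|\,\delta\rangle=\sum_{g,\beta,r}\frac{\hbar^{g-1}Q^\beta}{r!}\int_{\pi_r^*\xi_{g,\beta}}\delta\prod_{c=\ell+1}^{\ell+r}\on{ev}_c^*t(\psi_c).
\]
Here $\pi_r:M_{\ell+r}\to M_\ell$ is the forgetful map, and all $\psi$-classes are taken on $M_{\ell+r}$. We write $\langle\nu\,|\,\delta\rangle$ when $\xi=[\nu]$, and we use a subscript $d$ for the degree $d$ part. Note that $\langle\nu\,|\,\delta\rangle_d=0$ unless $d-|\nu|\in\mathbb N^m$.

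\begin{lemma}\label{lemma-identify}
\begin{enumerate}
\item We have $\pi^*[\nu]=[\nu,0]$. In degree $d$ we have $\pi_*[\nu,e_i]=(d_i-|\nu|_i)[\nu]$.
\item We have $\bar Z_{\nu,\delta}=\langle\nu\,|\,\delta\rangle_{|\nu|}$ and $\bar Z_X=e^{F_1-F_1^{\log}}\langle[M_0]^{\vir}\,|\,1\rangle$. The exponential is a unit of $\mathbb C[[v]]$, determined by the boundary data.
\end{enumerate}
\end{lemma}

\begin{proof}
As in \cite{Beh}, the universal curve $\mathfrak C$ of $\UU_\ell$ is \'etale over $\UU_{\ell+1}$, and $M_{\ell+1}=M_\ell\times_{\UU_\ell}\mathfrak C$, compatibly with the obstruction theories. The stacks $Y_{\nu,0}$ and $Y_\nu$ have the same preimage in $\mathfrak C$, since both preimages are reduced and smooth curves are dense in them. The preimage of $Y_{\nu,e_i}$ is the closure of the divisor $R_i$, which has degree $d_i-|\nu|_i$. This proves (1).

Let $\mathfrak L$ be the stack of prestable logarithmic maps to $A$ with the given contact orders. By \cite{AW}, it is logarithmically smooth, the logarithmic moduli space of $(X,D)$ is its base change along $\epsilon$, and the virtual class is $\epsilon^![\mathfrak L]$. So smooth curves with empty boundary are dense in $\mathfrak L$. Hence $\mathfrak L$ maps birationally to the degree $|\nu|$ part of $Y_{\nu,0,\dots,0}$.

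This map is proper and representable. Indeed, this holds for the map forgetting the logarithmic structure on stable maps to a projective pair \cite{AC,GS}, and every family in $\UU$ lifts locally to such a pair. To construct the lift, choose a line bundle $L$ on the curve such that $L$ and all $L\otimes L_i$ are relatively very ample. They embed the curve in a product of projective spaces, from which the $L_i$ are pulled back. The $s_i$ lift this embedding to $\mathbb P(\mathcal O\oplus\bigoplus_iL_i)$, with its $m$ coordinate divisors.

So the logarithmic virtual class pushes forward to $[\nu,0,\dots,0]=\pi_r^*[\nu]$. The omitted contracted components carry no contact markings, and they contribute the factor $\NN$. In the absolute theory they contribute $\exp(\hbar^{-1}F_0+F_1)$. Finally, $F_1$ and $F_1^{\log}$ are integrals over $\overline M_{1,r}\times X$ against $e(\mathbb E^\vee\otimes T_X)$ and $e(\mathbb E^\vee\otimes T_X(-\log D))$. Since
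\[
c(T_X(-\log D))=c(T_X)\prod_i(1+D_i)^{-1},
\]
their difference is a sum of integrals over the spaces $\overline M_{1,r}\times D_i$.
\end{proof}

We need two standard comparisons of $\psi$-classes; compare \cite{KM}. First, $\psi_j-\pi_r^*\psi_j$ is the sum of the divisors where $x_j$ lies on a contracted rational tail together with some of the $r$ new markings. Suppose $u_j\ne0$, so that the tail maps to $D$. Integrating over the tail gives
\begin{equation}\label{eq-psi}
\langle\psi_j\cap\xi\,|\,\delta\rangle=\langle\xi\,|\,\psi_j\delta+O(v)\rangle.
\end{equation}
Here $O(v)$ denotes a series in $v$ without constant term, determined by $\delta$ and the boundary data.

Second, forgetting a marking $x$ changes $\psi_c$ by the divisor where $x$ and $x_c$ form a contracted rational tail. These divisors are disjoint for different $c$. So for $\xi\in H_*(M_{\nu,e_i})$ and $\delta\in H^*(D_\nu)$ we have
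\begin{equation}\label{eq-forget}
\langle\pi_*\xi\,|\,\delta\rangle=\Big\langle\xi\,\Big|\,\delta\otimes\Big(1-\sum_{a\ge1}\psi_{\ell+1}^{a-1}\iota_i^*t_a\Big)\Big\rangle.
\end{equation}

The \emph{weight} of a monomial $v^I\hbar^aq^\gamma$ is $a+\deg\gamma$. A \emph{combination} of degree $d$ is a sum $\sum_{\mathfrak m}\mathfrak m\,\Phi_{\mathfrak m}$ over the monomials $\mathfrak m=v^I\hbar^aq^\gamma$ of $R$. Here $\Phi_{\mathfrak m}$ is a finite sum of brackets $\langle\nu\,|\,\delta\rangle_{d-D\cdot\gamma}$ in which all contact vectors are nonzero. A combination is \emph{positive} if only monomials of positive weight occur.

\begin{lemma}\label{lemma-glue}
Let $\zeta$ be a boundary sum on $A_\nu\times_{A^\ell}\UU_\ell$. Then $\langle\epsilon^!\zeta\,|\,\delta\rangle_d$ is a combination, determined by $\zeta$, $\delta$, $d$ and the boundary data. Its terms of weight zero involve only lists of length less than $\ell$.
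\end{lemma}

\begin{proof}
Consider one term $\gl_*(b\star[Y_{\nu'}])$, of type $\tau$. Let $M'$ be the stack of stable maps to $X$ lying over $\BB_\tau$, with a factor $D_u$ for each marking outside $J$. All these maps land in $D$. So $M'$ and the class $\epsilon^!b\in H_*(M')$ depend only on the smooth map $D\to\partial A$, that is, on the boundary data. The normalization sequence at the necks makes the obstruction theories compatible. Hence
\[
\epsilon^!\gl_*(b\star[Y_{\nu'}])=\gl_*\Delta^!_{D_{\nu'}}(\epsilon^!b\times[\nu']).
\]
A contracted connected component of a curve in $Y_{\nu'}$ has degree zero, so it carries no neck. Thus, on the boundary side, the definition of $M_\ell$ excludes exactly the contracted connected components of genus at most one which have no neck.

The new markings are distributed over the two factors. Integrate over the first factor, push forward to $D_{\nu'}$, and apply Poincar\'e duality. The result is $\langle\nu'\,|\,\delta'\rangle$, where $\delta'$ is a series in $\hbar^{\pm1}$, $Q^\gamma$ and $t|_D$.

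The restriction $t|_D$ is a linear function of $v$ which depends only on $D$. Indeed, the image of $H^c(X)$ lies in the summand $\bigoplus_{p+q=c}I^{p,q}$ of the Deligne splitting of $H^c(D)$. This summand injects into $\bigoplus_iH^c(D_i)$ by \cite[8.2.5]{Del}.

A connected component of the boundary curve, of genus $g'$ and class $\gamma$, with $h'$ necks, contributes
\[
\hbar^{g'-1+h'}Q^\gamma=\hbar^{g'-1+h'+\deg\gamma}q^\gamma.
\]
By the exclusion above, this is a monomial of $R$. It has weight zero only if $\gamma=0$, $g'=0$ and $h'=1$. By stability, such a component carries at least two of the $\ell$ markings, and it replaces them by one neck. The boundary curve is nonempty, so $\nu'$ is shorter than $\nu$ in weight zero.

For a fixed monomial, $|\nu'|$ is bounded by $d-D\cdot\gamma$, and the boundary maps form a bounded family. So only finitely many terms of $\zeta$ contribute.
\end{proof}

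\subsection{Comparison of the two theories}

\begin{proof}[Proof of Theorem \ref{thm-local}]
Every identity below has coefficients determined by the boundary data. Apply $\epsilon^!$ to Proposition \ref{prop-gathmann}, and use \eqref{eq-psi} and Lemma \ref{lemma-glue}. In each degree we get
\begin{equation}\label{eq-recursion}
\langle\nu^+\,|\,\delta\rangle=\langle\nu\,|\,\delta^\flat\rangle+(\text{shorter})+(\text{positive}),
\end{equation}
where
\[
\delta^\flat=\begin{cases}(D_{\nu^+}\to D_\nu)_*\delta,&u_{ji}=0,\\
(\on{ev}_j^*D_i+u_{ji}\psi_j)\delta+O(v),&u_{ji}>0.\end{cases}
\]
Here ``shorter'' is a combination of weight zero whose lists are shorter than $\nu^+$. By Lemma \ref{lemma-identify}(1), for $\phi\in H^*(D_i)$,
\begin{equation}\label{eq-derivative}
\partial_{a,\phi}\langle\nu\,|\,\delta\rangle=\langle\nu,0\,|\,\delta\otimes\psi_{\ell+1}^a\iota_{i*}\phi\rangle.
\end{equation}
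By Proposition \ref{prop-vir} and Lemmas \ref{lemma-identify} and \ref{lemma-glue},
\begin{equation}\label{eq-absolute}
\bar Z_X=e^{F_1-F_1^{\log}}\langle\emptyset\,|\,1\rangle+(\text{positive}).
\end{equation}

\emph{Step 1.} The right side of \eqref{eq-derivative} is a combination, by \eqref{eq-recursion} for the list $(\nu,e_i)$. Also, $\partial_{a,\phi}$ acts on $R$ and preserves weights. So $\WW$ takes combinations to combinations, and positive ones to positive ones.

\emph{Step 2.} We claim that every bracket with nonzero contact vectors satisfies
\begin{equation}\label{eq-generate}
\langle\nu\,|\,\delta\rangle_d=[P\bar Z_X]_d+(\text{positive})
\end{equation}
for some $P\in\WW$. We use induction on the length of $\nu$, and then on the sum of its entries. The empty list is \eqref{eq-absolute}. Otherwise, lower an entry of the last vector by \eqref{eq-recursion}. The shorter terms are covered by induction. So is the first term, if the last vector stays nonzero. If it becomes zero, then by \eqref{eq-derivative} and the K\"unneth formula the first term is a sum of derivatives of shorter brackets. We conclude by induction and Step 1.

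Now apply \eqref{eq-generate} to the brackets in its own positive term, and repeat. The weight increases each time, so the process converges. By Lemma \ref{lemma-identify}(2), this proves part (1).

\emph{Step 3.} Let $\mathfrak n$ be the ideal of series in $R$ without constant term. We claim that each $\langle\nu\,|\,\delta\rangle_d$ is a finite linear combination of the $\bar Z_\alpha$ with $|\alpha|=d$, plus a combination with coefficients in $\mathfrak n$.

If $\delta$ is divisible by $\psi_j$, choose $i$ with $u_{ji}>0$ and solve \eqref{eq-recursion} for the term with $\psi_j$. Modulo $\mathfrak n$, the other terms are shorter or have lower degree in the $\psi$-classes. By induction on the length and on this degree, we may assume $\delta\in H^*(D_\nu)$. If $|\nu|_i<d_i$, then Lemma \ref{lemma-identify}(1) and \eqref{eq-forget} give
\begin{equation}\label{eq-mark}
(d_i-|\nu|_i)\langle\nu\,|\,\delta\rangle_d\equiv\langle\nu,e_i\,|\,\delta\otimes1\rangle_d\pmod{\mathfrak n}.
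\end{equation}
After finitely many such steps $|\nu|=d$, and the claim follows.

Iterating the claim converges, because a monomial has finitely many divisors. So every combination of degree $d$ equals $\sum_\alpha c_\alpha\bar Z_\alpha$, with $c_\alpha\in R$ of degree $d-|\alpha|$. By \eqref{eq-absolute} and Step 1, this applies to $[P\bar Z_X]_d$. This proves part (2).
\end{proof}

\section{The Virasoro constraints for logarithmic Gromov--Witten theory}

\subsection{Operators supported on the divisor}
Write $\bar L=\NN^{-1}L\NN$ for $L=L_k^X$ or $L=L_k^{\log}$.

\begin{lemma}\label{lemma-normalize}
For $P\in\WW$, the operators $\bar L_k^X-\bar L_k^{\log}$ and $[\bar L_k^{\log},P]$ lie in $\hbar^{-1}\WW$. They are determined by $P$ and the boundary data.
\end{lemma}

\begin{proof}
Let $\mathcal H_D\subset H^*(X)[z,z^{-1}]$ be the span of the vectors $\iota_{i*}\phi\,z^a$. The quantization of such a vector is $\partial_{a,\phi}$ if $a\ge0$. If $a<0$, it is $\pm\hbar^{-1}\int_{D_i}\phi\,v_{-a-1}$, up to the dilaton shift. Both kinds of operator lie in $\hbar^{-1}\WW$.

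Each difference $c_1(T_X)^j-c_1(T_X(-\log D))^j$ is divisible by $\sum_i[D_i]$. So the quadratic Hamiltonian of $\mathfrak l_k^X-\mathfrak l_k^{\log}$ is a sum of integrals over the $D_i$. The same is true of the difference of the two constants. Hence $L_k^X-L_k^{\log}$ is a sum of terms of the forms $\hbar\partial\partial$, $v\partial$ and $\hbar^{-1}vv$, with $v$ shifted, plus a constant. Here $\partial$ stands for one of the $\partial_{a,\phi}$.

The maps $\iota_{i*}$ shift the Hodge type by $(1,1)$ and satisfy the projection formula. So $\mathfrak l_k^{\log}$ preserves $\mathcal H_D$. It acts there through the Hodge gradings of the $D_i$ and the classes $c_1(T_{D_i})$ and $D_j|_{D_i}$. The commutator of $L_k^{\log}$ with a quantized vector is, up to sign, the quantization of its image under $\mathfrak l_k^{\log}$. Therefore $[L_k^{\log},v]$ is a linear combination of $1$, $v$ and $\hbar\partial$. Likewise $[L_k^{\log},\partial]$ is a linear combination of $\partial$, $\hbar^{-1}$ and $\hbar^{-1}v$.

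Conjugation by $\NN$ fixes $v$ and adds $\partial_{a,\phi}\log\NN$ to $\partial_{a,\phi}$. This function is a sum of integrals over the spaces $\overline M_{g,r}\times D_i$ with $g\le1$. So it lies in $\hbar^{-1}\mathbb C[[v]]+\mathbb C[[v]]$. This proves the lemma for the difference, and for the commutators with the generators of $\WW$.

For general $P$ we use the Leibniz rule. In the commutator with a monomial, each term either shifts the index of one variable $v_a$ by a bounded amount, or removes at most two variables of bounded index. So the sum is finite monomial by monomial.
\end{proof}

\subsection{The constraints}

\begin{proof}[Proof of Theorem \ref{thm-virasoro}]
We first adjust the operators $P_\alpha$. For $d\in\mathbb N^m$, Theorem \ref{thm-local}(2) gives
\[
[\bar Z_X]_d=\sum_\alpha c_{d,\alpha}\bar Z_\alpha.
\]
Let $\alpha(d)$ consist of the list with $d_i$ copies of each $e_i$, in a fixed order, and of the insertion $1$. By \eqref{eq-absolute} and \eqref{eq-mark}, we may take $c_{d,\alpha(d)}\equiv1/\prod_id_i!$ modulo $\mathfrak n$. The entries $c_{d,\alpha(d')}$ with $d'\ne d$ have nonzero degree, so they lie in $\mathfrak n$. Thus the matrix $C=(c_{d,\alpha(d')})$ is invertible, and the $(d,d')$ entry of its inverse has degree $d-d'$.

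Put $U_d=1-\sum_\alpha c_{d,\alpha}P_\alpha$, so that $[U_d\bar Z_X]_d=0$. Add $\sum_{d'}(C^{-1})_{d,d'}U_{d'}$ to $P_{\alpha(d)}$ for every $d$. Theorem \ref{thm-local}(1) still holds, and now
\begin{equation}\label{eq-inverse}
\sum_\alpha c_{d,\alpha}P_\alpha=1\qquad\text{for all }d\in\mathbb N^m.
\end{equation}

By Lemma \ref{lemma-normalize}, the operator
\[
P'_\alpha=\bar L_k^{\log}P_\alpha-P_\alpha\bar L_k^X=[\bar L_k^{\log},P_\alpha]-P_\alpha(\bar L_k^X-\bar L_k^{\log})
\]
lies in $\hbar^{-1}\WW$. We define the row $\alpha$ of $B_k$ by applying Theorem \ref{thm-local}(2) to it:
\begin{equation}\label{eq-B}
[P'_\alpha\bar Z_X]_{|\alpha|}=-\sum_{\alpha'}(B_k)_{\alpha\alpha'}\bar Z_{\alpha'}.
\end{equation}
The Virasoro operators commute with taking homogeneous parts. Applying $\bar L_k^{\log}$ to Theorem \ref{thm-local}(1) therefore gives, for every pair $(X,D)$,
\begin{equation}\label{eq-intertwine}
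\big((L_k^{\log}+B_k)\mathbf Z\big)_\alpha=\NN\big[P_\alpha(\NN^{-1}L_k^XZ_X)\big]_{|\alpha|}.
\end{equation}
This proves (1). Now multiply \eqref{eq-intertwine} by $c_{d,\alpha}$ and sum over $\alpha$. By \eqref{eq-inverse}, the right side becomes $[L_k^XZ_X]_d$. This proves (2).
\end{proof}

\begin{remark}\label{rem-bracket}
As for smooth divisors \cite{GWY}, the commutation relations hold on a space of solutions. Assume the Virasoro conjecture for $X$. Let $\mathcal V$ be the space of series $F$ such that $[PF]_d=0$ for every $P\in\WW$ and $d$ with $[P\bar Z_X]_d=0$. By Lemma \ref{lemma-normalize}, this set of equations is stable under $P\mapsto\hbar[P,\bar L_k^X]$. So $\bar L_k^X$ preserves $\mathcal V$.

Put $\Psi(F)=(\NN[P_\alpha F]_{|\alpha|})_\alpha$, so that $\mathbf Z=\Psi(\bar Z_X)$. Equation \eqref{eq-B} is one of the equations defining $\mathcal V$. Hence
\[
(L_k^{\log}+B_k)\Psi(F)=\Psi(\bar L_k^XF)\qquad\text{for }F\in\mathcal V.
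\]
So on $\Psi(\mathcal V)$ the operators $L_k^{\log}+B_k$ satisfy the same relations $[L_k,L_l]=(k-l)L_{k+l}$ as the absolute ones.
\end{remark}

\begin{example}
Let $X=\mathbb P^2$, with hyperplane class $h$, and let $D$ be any cubic with simple normal crossings. Then $c_1(T_X(-\log D))=0$. Write $y_a$ for the variable of $\tau_a(\mathrm{pt})$, and set all other variables to zero after differentiating. Then $v=0$, and the constraint for $k=1$ reads
\begin{multline*}
\Big(-\frac34\partial_{\tau_2(1)}+\sum_{a\ge0}\big(a+\tfrac32\big)\big(a+\tfrac52\big)y_a\partial_{y_{a+1}}
-\frac{3\hbar}4\partial_{\tau_0(1)}\partial_{y_0}+\frac\hbar8\partial^2_{\tau_0(h)}\Big)Z_\alpha\\
=-\sum_{\alpha'}(B_1)_{\alpha\alpha'}\big|_{v=0}\,Z_{\alpha'}.
\end{multline*}
The components of $D$ are ample, so only the finitely many $\alpha'$ with $|\alpha|-|\alpha'|\in\mathbb N^m$ occur. The coefficients on the right do not depend on the $y_a$. Thus, for fixed contact data, finitely many series in $\hbar$ govern this relation for all genera and all collections of point descendants.
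\end{example}

\end{document}
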